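# Strict functoriality of big Cohen–Macaulay algebras, and its limits

Claude

*Autonomous unpublished manuscript*

**Abstract.** André proved that every local homomorphism of complete local domains lifts to a homomorphism of big Cohen–Macaulay algebras. We lift entire commutative diagrams of excellent domains, in all characteristics, provided that each arrow is either localized at a complete intersection point or has only a finite chain of factorizations. A commutative square shows that this proviso cannot be dropped. We also show that, in characteristic zero and in mixed characteristic, the algebra over the source cannot be prescribed arbitrarily, and that some big Cohen–Macaulay algebras map to no reduced one, hence to no perfectoid one.

## 1. Introduction

Rings are commutative, and regular sequences are not required to generate proper ideals. An algebra $B$ over a Noetherian local ring $(S,\mathfrak m)$ is *big Cohen–Macaulay* (BCM) if $B\ne\mathfrak mB$ and every system of parameters of $S$ is regular on $B$. An algebra $B$ over a Noetherian ring $R$ is *locally BCM* if $B_{\mathfrak p}$ is BCM over $R_{\mathfrak p}$ for every prime $\mathfrak p$. The absolute integral closure of a domain $R$ is denoted $R^+$.

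### Previous results

Hochster and Huneke proved weak functoriality of BCM algebras in equal characteristic [HH1, HH2]. André [An, Theorem 1.1.1], and independently Gabber [Ga], proved it in general: every local map $R\to R'$ of complete local domains is compatible with some map $C\to C'$ of BCM algebras. The strongest refinements I know are these.

* André treats finite chains of maps starting in mixed characteristic [An, Theorem 4.4.1].
* Bhatt proved that the $p$-adic completion of $R^+$ is BCM in residue characteristic $p$ [Bh, Corollary 5.17, Remark 5.18]. This handles every diagram of such rings that lifts to absolute integral closures.
* In characteristic $p$, Dietz proved that $C$ can be prescribed arbitrarily, and that any two BCM algebras map to a third [Di]. Analogues hold for perfectoid $R^+$-algebras [An, Theorem 4.1.1], [MS], [MSTWW, Appendix A]. They also hold in characteristic zero for algebras coming from ultraproducts [DRG, Mu].

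These constructions involve choices and need not preserve relations among the maps. For example, by the Artin–Schreier theorem, a faithful action of a finite group of order greater than $2$ never lifts to $R^+$.

### New results

Let $I$ be a small category. The factorizations $i\to k\to j$ of an arrow $\alpha:i\to j$ form a category, whose morphisms are the compatible arrows $k\to k'$. Call $\alpha$ *simple* if this category is isomorphic to a finite chain $\{0<\dots<n\}$. Every arrow of a free category is simple. In a poset, $i\le j$ is simple exactly when the interval $[i,j]$ is a finite chain.

**Theorem A.** *Let $i\mapsto R_i$ be a functor from $I$ to excellent domains and arbitrary ring homomorphisms. Suppose that each arrow $\alpha:i\to j$ satisfies at least one of the following conditions:*

*(i) the localization of $R_i$ at the kernel of $\alpha:R_i\to R_j$ is a complete intersection;*

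*(ii) $\alpha$ is simple.*

*Then the diagram **lifts**: there are a functor $i\mapsto B_i$ to rings and a natural transformation $R_i\to B_i$ making each $B_i$ a locally BCM $R_i$-algebra.*

*If the rings and maps are local, of residue characteristic $p>0$, one can instead take the $B_i$ to be perfectoid BCM algebras.*

André's main theorem is the case of complete local domains with $I=\{0<1\}$. Condition (i) places no restriction on the shape of the diagram.

**Corollary B.**

1. *Every diagram of excellent domains and injective maps lifts. In particular, every group action on an excellent domain extends to a locally BCM algebra.*
2. *Every diagram of finite maps between positive-dimensional complete local domains with isolated singularities lifts.*
3. *Let $I$ be a finite poset. All $I$-diagrams of complete local domains and local maps lift if and only if every interval of $I$ is a chain.*

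The other natural strengthening of André's theorem would allow an arbitrary $C$, as Dietz does. This is false outside characteristic $p$.

**Theorem C.** *Let $V$ be a field of characteristic zero or $\mathbb Z_p$. In the first case put $V'=V$ and $c=1$. In the second put $V'=\mathbb Z_p[p^{1/3}]$, with $c=p$ for odd $p$ and $c=4$ for $p=2$.*

1. *Consider the finite extension of complete local domains*
$$R=V[[X,Y,Z,w]]/(w^3-cXYZ)\ \subset\ R'=V'[[x,y,z]]$$
*given by $(X,Y,Z,w)=(x^3,y^3,z^3,c^{1/3}xyz)$. There is a BCM $R$-algebra $C$ with $w^2\in(X,Y,Z)C$. It has no $R$-algebra map to a BCM $R'$-algebra. Moreover, $C$ and $R'$ do not map to a common BCM $R$-algebra.*
2. *The regular ring $V[[x,y,z]]$ has a BCM algebra that maps to no reduced BCM algebra. For $V=\mathbb Z_p$, it therefore maps to no perfectoid BCM algebra.*

In characteristic zero, part (1) answers [DRG, Question 2.7]. Indeed, $C$ is not a "rational seed", because rational seeds are stable under base change [DRG, Theorem 3.5]. Also, $R$ is then a quotient singularity, yet $H^3_{\mathfrak m}(R)\to H^3_{\mathfrak m}(C)$ is not injective. So rational singularities need not be BCM-rational in the sense of [MS, §3], where all BCM algebras are tested.

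I do not know whether "complete intersection" can be weakened to "Cohen–Macaulay" in Theorem A.

### Sources of the methods

Section 3 uses Gabber's device of inverting $(g^{1/p^n})_n$ in a product [Ga]. It handles complete intersections by killing roots of their equations, as in [ČS], and uses reduction modulo primes in the spirit of [HH2, AS]. Section 6 is a cosimplicial form of Hochster's algebra modifications, preceded by one step with divided powers. The phenomenon there is related to Roberts's example on solid closure [Ro].

## 2. Preliminaries

### Quasi-regular sequences

For a sequence $y=y_1,\dots,y_d$ in a ring $A$, put
$$N(y;A)=\ker\big((A/yA)[Y_1,\dots,Y_d]\to \operatorname{gr}_{yA}A\big).$$
The sequence is *quasi-regular* if $N(y;A)=0$. Regular and Koszul-regular sequences are quasi-regular [St, Tag 062I]. A sequence $y$ is quasi-regular if and only if it is regular on the $y$-adic completion [BH, Theorem 8.5.1]. We use four facts.

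**(Q1)** Each graded piece of $N(y;A)$ depends only on the rings $A/(y)^n$. Its formation commutes with products, with filtered colimits, and with base changes that are flat modulo every $(y)^n$.

**(Q2)** If $(h_1^{e_1},\dots,h_r^{e_r},y)$ is quasi-regular on $A$, with all $e_i\geq1$, then $y$ is quasi-regular on $A/(h)$. To see this, complete along the sequence. A sequence is regular if a sequence of its powers is [St, Tag 07DV]. Now use (Q1).

**(Q3)** Suppose $A\to A'$ is surjective with kernel killed by $\sigma$, and $N(y;A)=0$. Then $\sigma N(y;A')=0$. Indeed, a relation in $A'$ lifts to a relation in $A$ after multiplication by $\sigma$.

**(Q4)** If a system of parameters of $(S,\mathfrak m)$ is quasi-regular on an $S$-algebra $A\ne\mathfrak mA$, then the $\mathfrak m$-adic completion of $A$ is BCM [BH, Theorem 8.5.1, Corollary 8.5.3].

### Three cited theorems

**(T1)** Let $T$ be an excellent domain and $p$ a prime number. Then $T^+/p$ is locally BCM over $T/p$ [Bh, Theorem 1.1]. When $p=0$ in $T$, this is due to [HH1].

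**(T2)** Let $M$ be a module over a catenary Noetherian domain $R$. Suppose $H^i_{\mathfrak p}(M_{\mathfrak p})=0$ for all primes $\mathfrak p$ and all $i<\operatorname{ht}\mathfrak p$. Then every system of parameters of each $R_{\mathfrak p}$ is regular on $M_{\mathfrak p}$ [Bh, Corollary 2.8].

**(T3)** A regular homomorphism of Noetherian rings is a filtered colimit of smooth ones (Popescu; [St, Tag 07GC]).

### Perfectoid rings

Fix $p$. We use perfectoid rings as in [BS] and [ČS, §2.1], so perfect $\mathbb F_p$-algebras are included. They are reduced and $p$-adically complete. They are stable under products and under completion along finitely generated ideals containing $p$. Up to $p$-adic completion, they are also stable under:

* filtered colimits and ind-étale extensions;
* adjoining variables together with their $p$-power roots;
* quotients by ideals generated by compatible systems of $p$-power roots.

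The $p$-adic completion of an absolutely integrally closed domain is perfectoid. Every $p$-complete quotient of a perfectoid ring has an initial map to a perfectoid ring [BS, Corollary 7.3].

Below, "roots" means a compatible system of $p$-power roots. We need André's flatness lemma in the form given by the proof of Bhatt and Scholze.

**Lemma 2.1.** *Let $A$ be perfectoid. The initial perfectoid $A$-algebra equipped with roots of a given family of elements of $A$ is flat over $A$ modulo every $p^n$.*

*Proof.* By iteration and filtered colimits, it suffices to treat one element $a$. Let $(W,\xi)$ be the perfect prism with $W/\xi=A$, and lift $a$ to $\tilde a\in W$. The element $t-\tilde a$ of $W\langle t^{1/p^\infty}\rangle$ is regular relative to $W$. By [BS, Proposition 3.13], the prismatic envelope
$$W\langle t^{1/p^\infty}\rangle\{(t-\tilde a)/\xi\}$$
is $(p,\xi)$-completely flat over $W$. So is its completed perfection, since Frobenius is bijective on $W$. The reduction of this perfection modulo $\xi$ has the required universal property, by the equivalence between perfect prisms and perfectoid rings [BS, Lemma 3.9, Theorem 3.10]. ∎

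For any ring $D$, let $D_\infty$ be the initial perfectoid $D$-algebra equipped with roots $(g^{1/p^n})_n$ of every $g\in D$. To construct it, start from the $p$-adic completion of
$$\mathbb Z[t_g^{1/p^\infty}:g\in D]/(t_p-p),$$
which is perfectoid. Divide by the closed ideal generated by $\ker(\mathbb Z[t_g]\to D)$, and apply [BS, Corollary 7.3]. By the universal property, $D\mapsto D_\infty$ is a functor that commutes with filtered colimits up to $p$-adic completion.

**Lemma 2.2.** *Suppose $D$ is an absolutely integrally closed domain, or a power series ring in finitely many variables over a Cohen ring. Then $D_\infty/p^n$ is flat over $D/p^n$ for all $n$.*

*Proof.* In the first case, apply Lemma 2.1 to the $p$-adic completion of $D$.

In the second case, $\mathbb Z\to D$ is regular. By (T3), we may replace $D$ by a local ring of a smooth $\mathbb Z$-algebra. It is then a localization of an étale $\mathbb Z[t_1,\dots,t_m]$-algebra. The $p$-adic completion of
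$$D\otimes_{\mathbb Z[t]}\mathbb Z[p^{1/p^\infty},t^{1/p^\infty}]$$
is perfectoid and is flat over $D$ modulo $p^n$. The ring $D_\infty$ is obtained from it by universally adjoining roots of the remaining elements of $D$. Apply Lemma 2.1. ∎

## 3. A functor on marked rings

A *marked ring* is a triple $(S,D,P)$ of one of the two types below. In both, $(S,\mathfrak m)$ is a complete equidimensional Noetherian local ring and $P$ is a prime of $D$.

* **Type I:** $D=S$, and $S_P$ is a complete intersection.
* **Type II:** $D=(S/\mathfrak q)^+$ for a minimal prime $\mathfrak q$ of $S$.

The type is part of the data. A morphism consists of a local map $S\to S'$ and a compatible map $D\to D'$ under which $P'$ contracts to $P$. We allow no morphisms from type II to type I.

**Proposition 3.1.** *There is a functor $G$ from marked rings to rings, with a natural map $D\to G(S,D,P)$, such that $G(S,D,P)$ is a BCM $S$-algebra. It is perfectoid if the residue characteristic is positive.*

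Morphisms preserve the residue characteristic, so we may fix it. We will construct a functor $F$, a natural ring map $\phi:D\to F$, and natural elements $\sigma_g\in F$ for $g\in D$. Regarding $F$ as a $D$-algebra through $\phi$, we will prove:

* **(F1)** $\sigma_g^n$ divides $\phi(g)$ for every $n$.
* **(F2)** In type II, $F\ne\mathfrak mF$, and some system of parameters of $S/\mathfrak q$ is quasi-regular on $F$.
* **(F3)** In type I, $\sigma_gN(y;F)=0$ for some $g\notin P$ and some system of parameters $y$ of $S$.

### Deduction of the proposition

Put $F'=F[\sigma_g^{-1}:g\notin P]$, and let $G$ be its $\mathfrak m$-adic completion. This is functorial.

We claim that $F'\ne\mathfrak mF'$. An object of type I maps to one of type II with the same $S$: choose a minimal prime $\mathfrak q\subset P$ and a prime of $(S/\mathfrak q)^+$ above $P$. So it suffices to treat type II.

If $F'=\mathfrak mF'$, then some product $\sigma_{g_1}\cdots\sigma_{g_l}$ with $g_i\notin P$ lies in $\mathfrak mF$. By (F1),
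$$\phi(g_1\cdots g_l)\in\bigcap_n\mathfrak m^nF.$$
The nonzero element $g_1\cdots g_l$ of $D$ divides a nonzero element $s\in S/\mathfrak q$. Thus $s$ vanishes in the completion $\widehat F$. But $\widehat F$ is BCM over the domain $S/\mathfrak q$ by (F2) and (Q4), and $s$ is a unit or a parameter. This is a contradiction.

Now (F2), (F3), (Q1) and (Q4) show that $G$ is BCM over $S$ in type I, and over $S/\mathfrak q$ in type II. In the latter case it is also BCM over $S$, because $\dim S/\mathfrak q=\dim S$.

In positive residue characteristic, $F$ will be a localization of a perfectoid ring. Hence $G$ is perfectoid.

### A presentation in type I

Write $S=Q/\mathfrak a$ with $Q=\Lambda[[X_1,\dots,X_m]]$. Here $\Lambda$ is a Cohen ring in positive residue characteristic, and a field otherwise. Let $\tilde P\subset Q$ be the preimage of $P$, and let $r=\operatorname{ht}\mathfrak a$.

Since $S$ is equidimensional and $S_P$ is a complete intersection, $\mathfrak aQ_{\tilde P}$ is generated by $r$ elements $f_1,\dots,f_r\in\mathfrak a$. The ideal $\tilde P\mathfrak a$ has height $r$. By prime avoidance for cosets, we can alter the $f_i$ successively by elements of this ideal so that they form a regular sequence in $Q$. By Nakayama's lemma they still generate $\mathfrak aQ_{\tilde P}$.

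We can therefore choose $g\in Q\setminus\tilde P$ and a sequence $y$ such that
$$g\mathfrak a\subset(f)\subset\mathfrak a,\qquad (f,y)\text{ is a system of parameters of }Q. \tag{1}$$
The image of $y$ is a system of parameters of $S$.

### Construction in residue characteristic $p$

Set
$$F=\Big(\prod_{n\ge0}D_\infty\Big)\Big/\bigoplus_{n\ge0}D_\infty,\qquad \phi(g)=(g)_n,\qquad \sigma_g=(g^{1/p^n})_n.$$
This is the localization of the product at the idempotents of cofinite support. Property (F1) is clear.

*Proof of (F2).* Choose a system of parameters of $S/\mathfrak q$, starting with $p$ if $p\ne0$ there. It is regular on $D$ by (T1). It is therefore quasi-regular on $D_\infty$ and on $F$, by Lemma 2.2 and (Q1).

Let $\bar k$ be the algebraically closed residue field of $D$. The map $D\to\bar k$ extends to $D_\infty$. Hence $F/\mathfrak mF$ maps to the nonzero ring $\prod\bar k/\bigoplus\bar k$.

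*Proof of (F3).* Use (1). Let $A_1$ and $A_2$ be the respective $p$-adic completions of
$$Q_\infty/(f_1^{1/p^\infty},\dots,f_r^{1/p^\infty})\quad\text{and}\quad Q_\infty/(h^{1/p^\infty}:h\in\mathfrak a).$$
Both are perfectoid. In these quotients $p$ is nilpotent modulo $(y)$, so completion does not change $N(y;-)$.

By Lemma 2.2, $(f,y)$ is quasi-regular on $Q_\infty$. By (Q2) and passage to the colimit, $N(y;A_1)=0$.

For $h\in\mathfrak a$ we have $gh=0$ in $A_1$. Since $A_1$ is reduced, $g^{1/p^n}h^{1/p^l}=0$ for all $n$ and $l$. Thus (Q3) gives
$$g^{1/p^n}N(y;A_2)=0\quad\text{for all }n.$$

Let $\bar g\in S$ be the image of $g$. Choose a set-theoretic section of $Q\to S$ taking $\bar g$ to $g$. It equips $A_2$ with roots of all elements of $S$, and so defines an $S$-algebra map $S_\infty\to A_2$.

Conversely, $Q_\infty\to S_\infty$ factors through $A_2$, because $S_\infty$ is reduced and complete. The composite $S_\infty\to A_2\to S_\infty$ is the identity by the universal property. Hence $\bar g^{1/p^n}$ kills $N(y;S_\infty)$ for every $n$. Now (Q1) gives (F3).

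### Construction in residue characteristic zero

In type I, let $T$ range over the finitely generated subrings of $D$. In type II, let $T$ range over the integral closures in $D$ of such subrings. Set
$$F=\varinjlim_T\ \prod_{p\text{ prime}}T/pT,\qquad \phi(g)=(g^p)_p,\qquad \sigma_g=(g)_p.$$
A morphism of marked rings carries each such $T$ into one for the target, so $F$ is a functor. The map $\phi$ is a ring homomorphism. For (F1), take $T$ containing $g$ and $1/n!$; the factors with $p\le n$ then vanish.

*Proof of (F3).* Use (1). By (T3), write $Q=\varinjlim Q_\lambda$ with $Q_\lambda$ smooth over $\mathbb Z[X]$. Choose finitely many generators $h$ of $\mathfrak a$, including the $f_i$. For large $\lambda$, the elements $h,g,y$ lift compatibly to $Q_\lambda$ and satisfy
$$g(h)\subset(f),\qquad \sqrt{(f,y)}=\sqrt{(X)}.$$
Put $T_\lambda=Q_\lambda/(h)$, so that $S=\varinjlim T_\lambda$. Finitely generated rings are finitely presented, so
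$$F=\varinjlim_\lambda\prod_pT_\lambda/p.$$

The ring $Q_\lambda/p$ is smooth over $\mathbb F_p[X]$. Every prime of it containing the $m$ elements $(f,y^p)$ has height at least $m$. These elements are therefore Koszul-regular. By (Q2) and (Q3), $g$ kills $N(y^p;T_\lambda/p)$. Taking products and colimits gives (F3).

*Proof of (F2).* Choose a finite inclusion $Q=k[[X]]\subset S/\mathfrak q$, so that $D=Q^+$. The rings $T_0^+\subset D$, with $\mathbb Z[X]\subset T_0\subset Q$ finitely generated, are cofinal in the system defining $F$.

By (T3), the inclusion $T_0\to Q$ factors over $\mathbb Z[X]$ through a smooth $\mathbb Z[X]$-algebra $T_1$. Passing to a connected component, we may assume $T_1$ is a domain. Let $T_2$ be its image in $Q$, and extend $T_1\to T_2$ to $T_1^+\to T_2^+\subset D$.

The integral closure of $T_0$ in $T_1^+$ maps isomorphically onto $T_0^+\subset D$. Indeed, it is an absolute integral closure of $T_0$, and the map is injective on $T_0$. Thus the transition map $T_0^+\to T_2^+$ factors through $T_1^+$.

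By (T1), the sequence $X^p$ is Koszul-regular on $T_1^+/p$ for every $p$. So every element of $N(\phi(X);F)$ vanishes, by (Q1).

Finally, $D\to\bar k$ induces a map from $F/\mathfrak mF$ to the analogous colimit for $\bar k$. Each term of that colimit is a nonzero ring. This is because a finitely generated domain has a prime of positive residue characteristic, and so does every integral extension of it. Hence $F\ne\mathfrak mF$.

This completes the proof of Proposition 3.1. ∎

## 4. Proof of Theorem A

We first lift the diagram over each slice category $I/j$, and then take a product.

**Step 1: the slices.** Fix an object $j$ and a prime $\mathfrak p\subset R_j$. For $\alpha:i\to j$, let $S_\alpha$ be the completed local ring of $R_i$ at $\alpha^{-1}(\mathfrak p)$. It is equidimensional by excellence. These rings and their local maps form a functor on $I/j$.

Choose a minimal prime $\mathfrak q$ of $S_{\mathrm{id}_j}$, and put $\Omega=(S_{\mathrm{id}_j}/\mathfrak q)^+$. By flatness of completion, $R_j\to\Omega$ is injective. We now attach a marked ring to each $\alpha$.

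Suppose first that $\alpha$ is not simple. Put $D_\alpha=S_\alpha$ and $P_\alpha=\ker(S_\alpha\to\Omega)$. This prime lies over $\ker(R_i\to R_j)$. By condition (i) and regularity of the formal fibres, $(S_\alpha)_{P_\alpha}$ is a complete intersection. This gives a marked ring of type I.

Now suppose that $\alpha$ is simple, with chain of factorizations $\{0<\dots<n\}$. Call $n$ its length. The factorizations of $\alpha$ are exactly the morphisms out of $\alpha$ in $I/j$. If $\alpha\to\beta$ is the $l$-th one, then the factorizations of $\beta$ form the chain $\{l<\dots<n\}$. It follows that:

* every morphism out of a simple object has a simple target;
* if $n=0$, then $\alpha=\mathrm{id}_j$;
* if $n>0$, every nonidentity morphism out of $\alpha$ factors uniquely through a first step $\alpha\to\alpha'$, where $\alpha'$ has length $n-1$.

So a functor on the simple objects is specified freely by its values on objects and first steps.

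For $n=0$, put $D_\alpha=\Omega$. For $n>0$, choose a minimal prime $\mathfrak q_\alpha$ of $S_\alpha$ contained in the kernel of $S_\alpha\to D_{\alpha'}$. Extend this map to
$$D_\alpha:=(S_\alpha/\mathfrak q_\alpha)^+\longrightarrow D_{\alpha'}.$$
This is possible because the target is an absolutely integrally closed domain. With $P_\alpha=\ker(D_\alpha\to\Omega)$, we get a marked ring of type II.

For a morphism $\alpha\to\beta$ with $\alpha$ not simple, use the map $S_\alpha\to S_\beta\to D_\beta$. We have now defined a functor from $I/j$ to marked rings. Composing with $G$ gives a functor $G_{j,\mathfrak p}$ on $I/j$ whose value at $\alpha$ is a BCM $S_\alpha$-algebra.

**Step 2: the product.** Define
$$B_i=\prod_{\alpha:i\to j}\ \prod_{\mathfrak p\in\operatorname{Spec}R_j}G_{j,\mathfrak p}(\alpha),$$
where $j$ also varies. For $h:i\to i'$, define the $(\beta,\mathfrak p)$-component of $B_i\to B_{i'}$ to be
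$$B_i\xrightarrow{\ \mathrm{pr}\ }G_{j,\mathfrak p}(\beta h)\xrightarrow{\ G_{j,\mathfrak p}(h)\ }G_{j,\mathfrak p}(\beta).$$
This makes $B$ a functor, and the diagonal maps $R_i\to B_i$ are natural.

**Step 3: the BCM property.** Let $\mathfrak r\subset R_i$ be a prime of height $n$. Choose $x_1,\dots,x_n\in\mathfrak r$ with $\operatorname{ht}(x_1,\dots,x_l)=l$ for each $l$.

In any $S_\alpha$, the terms preceding the first unit of this sequence form part of a system of parameters. Hence the sequence is regular on every factor of $B_i$, and so on $B_i$. Therefore $H^l_{\mathfrak r}((B_i)_{\mathfrak r})=0$ for $l<n$.

The factor indexed by $(\mathrm{id}_i,\mathfrak r)$ shows that $B_i\otimes_{R_i}\kappa(\mathfrak r)\neq0$. By (T2), $B_i$ is locally BCM.

For the last assertion of the theorem, use only the maximal ideals $\mathfrak p$ in Step 2. A nonempty product of perfectoid BCM algebras is perfectoid and BCM. ∎

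## 5. A square that does not lift

**Proposition 5.1.** *In every characteristic, equal or mixed, there is a commutative square of finite maps of complete local domains that is compatible with no commutative square of BCM algebras.*

*Proof.* Let $V$ be a field or a complete discrete valuation ring. Let $\tau$ interchange the variables of $\Lambda=V[[s,s']]$. Put
$$Q=\Lambda[[t,u]],\qquad R=\Lambda^\tau+(t,u)Q.$$
Both rings are finite over $\Lambda^\tau[[t,u]]$. Thus $R$ is a complete local domain, and $t,u$ is part of a system of parameters. Let $\rho:Q\to\Lambda$ kill $t$ and $u$. The square
$$\begin{array}{ccc}R&\hookrightarrow&Q\\ \downarrow&&\ \downarrow{\scriptstyle\rho}\\ Q&\xrightarrow{\ \tau\rho\ }&\Lambda\end{array}$$
commutes, where both maps out of $R$ are the inclusion.

Suppose it is compatible with a square of BCM algebras, with $B$ over $R$. The relation $u(st)=t(su)$ holds in $R$, so $st=tb$ for some $b\in B$. Since $t$ is a nonzerodivisor on both algebras over $Q$, the element $b$ maps to $s$ in each.

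In the algebra over $\Lambda$, the image of $b$ is then both $s$ and $s'$. This is impossible, because $s-s'$ is a parameter of $\Lambda$. ∎

Only the diagonal of this square violates the hypothesis of Theorem A. So that hypothesis cannot be waived even for one arrow.

*Proof of Corollary B.* In (1), each localization in condition (i) is a field. In (2), no kernel is a maximal ideal, so each such localization is regular. The "if" direction of (3) is condition (ii).

Conversely, suppose an interval $[a,d]$ of $I$ contains incomparable elements $b,b'$. Send $i\in I$ to $\{e\in\{b,b'\}:e\le i\}$. This is an order-preserving map to the square of subsets of $\{b,b'\}$, and it is an isomorphism on $\{a,b,b',d\}$. Pulling back the square of Proposition 5.1 gives an $I$-diagram that does not lift. ∎

## 6. Proof of Theorem C

Let $V$ be $\mathbb Z_p$ or a field of characteristic zero. In the field case let $p$ be any prime, so that all reductions modulo $p$ are zero. We call internal degrees *weights*, to distinguish them from cohomological degrees.

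**Proposition 6.1.** *Let $A$ be an $\mathbb N$-graded ring with $A_0=V$, finite free over a graded polynomial subring $V[x_1,x_2,x_3]$. Let $u\in A$ be homogeneous, and put $e=\operatorname{wt}(x_1x_2x_3)-\operatorname{wt}(u)$. Assume:*

*(a) $u^n/n!\in A$ for all $n$;*

*(b) in both $A$ and $A/p$, the ideal $(x_1,x_2,x_3):u$ vanishes in weights less than $e$.*

*Then the completion of $A$ at its homogeneous maximal ideal has a BCM algebra $C$ with $u\in(x_1,x_2,x_3)C$.*

*Proof.* Write $x=x_1,x_2,x_3$. Call a $\mathbb Z$-graded cosimplicial $A$-algebra $E$ *nonnegative* if its terms are $\mathbb Z$-torsion-free and $H^0$ and $H^1$ of both $E$ and $E/p$ vanish in negative weights. We will kill cohomology classes while preserving this property. It prevents the final algebra from degenerating.

Under the Dold–Kan correspondence, let $K_i$ be the cosimplicial abelian group attached to $\mathbb Z$ in degree $i$. For $i\ge1$, let $L_i$ be the one attached to $\mathbb Z\xrightarrow{1}\mathbb Z$ in degrees $i-1,i$. There is an exact sequence
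$$0\to K_i\to L_i\to K_{i-1}\to0$$
with finite free terms, so it splits termwise. Maps $K_i\to E$ correspond to normalized $i$-cocycles.

**Step 1: killing a class of nonnegative weight.** Let $E$ be nonnegative, and let $\zeta$ be a normalized $i$-cocycle of weight $v\ge0$, with $i\geq1$. Give $K_i$ and $L_i$ weight $v$, and form
$$E'=E\otimes_{\operatorname{Sym}K_i}\operatorname{Sym}L_i.$$
Each term of $E'$ is a polynomial ring over the corresponding term of $E$, and $\zeta$ becomes a coboundary in $E'$.

The filtration by polynomial degree splits termwise. Its graded pieces are $E\otimes_{\mathbb Z}\operatorname{Sym}^nK_{i-1}$. By Eilenberg–Zilber, the weight $m$ part of such a piece is homotopy equivalent to the tensor product of two complexes:

* the weight $m-nv$ part of $E$;
* a complex of free abelian groups in degrees $\ge0$.

If $m<0$, the first has $H^0=H^1=0$, and therefore so does the tensor product. The same argument applies modulo $p$. Hence $E'$ is nonnegative.

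**Step 2: killing the class of $u/(x_1x_2x_3)$.** Let $E_0$ be the Čech cosimplicial ring
$$E_0^q=\prod_{(i_0,\dots,i_q)\in\{1,2,3\}^{q+1}}A[(x_{i_0}\cdots x_{i_q})^{-1}].$$
Since $x$ is regular on $A$,
$$H^0(E_0)=A,\qquad H^1(E_0)=0,\qquad H^2(E_0)=H^3_{(x)}(A).$$
The same holds modulo $p$.

Let $\omega\in E_0^2$ be the alternating cocycle with $(1,2,3)$-component $u/(x_1x_2x_3)$. It is normalized and has weight $-e$. Its class has annihilator $(x):u$, and likewise over $A/p$.

By (a), all $\omega^n/n!$ lie in $E_0^2$. In torsion-free rings, the elements having all their divided powers form an additive subgroup, preserved by ring maps. The image of $K_2\to E_0$ is generated by the images of $\omega$ under cosimplicial operators. So this map extends to the divided power algebra $\Gamma K_2$. Put
$$E_1=E_0\otimes_{\Gamma K_2}\Gamma L_2,$$
with $L_2$ of weight $-e$. Termwise, this is a divided power polynomial ring over $E_0$. The cocycle $\omega$ is a coboundary in $E_1$. There is a termwise split filtration with graded pieces $E_0\otimes_{\mathbb Z}\Gamma^nK_1$.

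We claim that $\Gamma^nK_1$ is contractible for $n\ge2$. This is a case of the décalage formula of Quillen and Illusie, and can be checked directly. The dual of $\Gamma^nK_1$ is the part of polynomial degree $n$ in the bar complex $q\mapsto\mathbb Z[s]^{\otimes q}$. That complex computes $\operatorname{Tor}^{\mathbb Z[s]}_*(\mathbb Z,\mathbb Z)$, which lives in polynomial degrees $0$ and $1$. For $n\ge2$ we therefore have an acyclic complex of finite free abelian groups. It is contractible, and so is its dual.

Only the graded pieces $n=0,1$ thus contribute to cohomology. The piece $n=1$ is homotopy equivalent to $E_0[-1]\theta$, where $\theta$ is a symbol of weight $-e$. The connecting map sends $\theta$ to $\pm[\omega]$. Hence
$$H^0(E_1)=A,\qquad H^1(E_1)=\big((x):u\big)\theta.$$
The same computation applies to $E_1/p$ over $A/p$. By (b), $E_1$ is nonnegative.

**Step 3: iteration.** Suppose $E_r$ is nonnegative. The $p$-torsion subgroup $H^2(E_r)[p]$ is a quotient of $H^1(E_r/p)$. So all nonzero homogeneous classes in $H^1(E_r)$ and $H^2(E_r)[p]$ have nonnegative weight.

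Kill all these classes by Step 1, taking the filtered colimit over finite sets of classes. This gives a nonnegative $E_{r+1}$. Then $E=\varinjlim E_r$ is nonnegative, and
$$H^1(E)=0,\qquad H^2(E)[p]=0.$$

Put $B=H^0(E)$. It is a torsion-free $\mathbb N$-graded $A$-algebra. The long exact sequence for multiplication by $p$ gives
$$H^0(E/p)=B/p,\qquad H^1(E/p)=0.$$
Each $E^q$ is a free $E_0^q$-module with $1$ in a basis. Thus $B\ne0$, and $B/p\ne0$ when $V=\mathbb Z_p$. Since $B$ has no negative weights, it follows that $B\ne\mathfrak mB$, where $\mathfrak m$ is the homogeneous maximal ideal of $A$.

**Step 4: depth and the relation on $u$.** Put $M=\operatorname{coker}(E^1\to E^2)$. The sequence
$$0\to B\to E^0\to E^1\to E^2\to M\to0$$
is exact. The elements $x$ generate the unit ideal of each $E^q$, so the Koszul cohomology of $E^q$ vanishes. Dimension shifting gives
$$H^i(x;B)\cong H^{i-3}(x;M).$$
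Hence $x$ is Koszul-regular on $B$, and there is an isomorphism
$$\delta:B/xB\xrightarrow{\ \sim\ }(0:_Mx).$$

The same argument applied to $E/p$ shows that $x$ is Koszul-regular on $B/p$. Thus the system of parameters $x$, or $(p,x)$ when $V=\mathbb Z_p$, is Koszul-regular on $B$. By (Q4), the $\mathfrak m$-adic completion $C$ of $B$ is BCM over $\widehat A$.

Finally, the construction of $\delta$ is natural and also applies to $E_0$. Since $E_0^3$ has no $x$-torsion, it gives
$$\delta_0:A/xA\xrightarrow{\ \sim\ }(0:_{H^2(E_0)}x)=A\cdot[1/(x_1x_2x_3)].$$
So $\delta_0(u)=u\delta_0(1)$ is a multiple of $[\omega]$, which vanishes in $H^2(E)$. Therefore $\delta(u)=0$, that is, $u\in xB$. ∎

*Proof of Theorem C(1).* Apply Proposition 6.1 to
$$A=V[X,Y,Z,w]/(w^3-cXYZ),$$
with all variables of weight one, parameters $X,Y,Z$, and $u=w^2$. Here $e=1$. Condition (b) holds because $A/(X,Y,Z)$ is free over $V$ on $1,w,w^2$.

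Condition (a) is automatic over a field. Over $\mathbb Z_p$, we have $w^{2n}\in c^{\lfloor2n/3\rfloor}A$. For odd $p$,
$$v_p(n!)\le\lfloor n/2\rfloor\le\lfloor2n/3\rfloor.$$
For $p=2$ and $n\ge1$,
$$v_2(n!)\le n-1\le2\lfloor2n/3\rfloor.$$
So (a) holds, and we obtain a BCM $R$-algebra $C$ with $w^2\in(X,Y,Z)C$.

Every BCM algebra $C'$ over the regular ring $R'$ is faithfully flat (see [An, §2.4]). An $R$-algebra map $C\to C'$ would therefore give
$$c^{2/3}(xyz)^2\in(x^3,y^3,z^3)C'\cap R'=(x^3,y^3,z^3)R',$$
which is false.

If $C$ and $R'$ mapped to a common BCM $R$-algebra, its completion would be BCM over $R'$ by (Q4). We have just excluded this. ∎

*Proof of Theorem C(2).* Apply Proposition 6.1 to $A=V[x,y,z,\varepsilon]/(\varepsilon^2)$, where $x,y,z$ have weight one and $\varepsilon$ has weight six. Take the parameters $x^3,y^3,z^3$ and
$$u=\varepsilon+p(xyz)^2.$$
Then $e=3$. Condition (a) holds because both summands of $u$ have all their divided powers in $A$.

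For (b), a homogeneous element $r$ of weight less than three is a polynomial in $x,y,z$. If $ru\in(x^3,y^3,z^3)$, comparing coefficients of $\varepsilon$ gives $r=0$. This holds in both $A$ and $A/p$.

The resulting algebra $C$ is BCM over $V[[x,y,z]]$. A map from $C$ to a reduced BCM algebra $C'$ would kill $\varepsilon$, giving $p(xyz)^2\in(x^3,y^3,z^3)C'$. This contradicts the faithful flatness of $C'$ over $V[[x,y,z]]$. ∎
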